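\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\OO{\mathbb O}\def\LL{\mathbb L}\def\bH{\mathbb H}
\def\bS{\mathbf S}\def\bP{\mathbf P}\def\sC{\mathscr C}
\def\cN{\mathcal N}\def\cL{\mathcal L}\def\cF{\mathcal F}
\def\frt{\mathfrak t}\def\frz{\mathfrak z}\def\frh{\mathfrak h}\def\frl{\mathfrak l}
\def\frC{\mathfrak C}\def\frF{\mathfrak F}
\def\tW{\widetilde W}\def\tC{\widetilde{\mathfrak C}}
\def\aff{\mathrm{aff}}\def\D{\mathrm D}\def\modu{\textup{-mod}}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
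\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Integral character sheaves]{Derived categories of integral character sheaves:\\ affine Schur algebras and formality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the dg category of character sheaves on a complex reductive group with modules over an explicit graded affine Schur algebra. This holds in every pretty good characteristic, including those dividing the order of the Weyl group, and over $\ZZ$ for $GL_n$. It extends a theorem of P.~Li for complex coefficients. We show that none of the three conditions defining a pretty good prime can be dropped.
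\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
For a connected complex reductive group $G$ and a commutative ring $k$, write $\Ch(G/G;k)$ for the dg category of sheaves of $k$-modules on $G/G$, in the classical topology, whose singular support is nilpotent. For $k=\CC$ this category was computed by Li, in \cite{Li1} for simply-connected $G$ and in \cite{Li2} in general. We compute it with integral and modular coefficients, without inverting the order of the Weyl group.

Choose a maximal torus $T$ with Weyl group $W$, and let $W^\aff\subset\tW=X_*(T)\rtimes W$ be the affine Weyl group. For $x\in\frt$ put $G_x=Z_G(e^{2\pi ix})^\circ$. Its Weyl group is the stabilizer $W_x$ of $x$ in $W^\aff$. As in \cite{Li2}, let $\tC_G$ be the $\tW$-set of triples $c=(\epsilon_c,B_c,F_c)$, where
\begin{itemize}
\item $\epsilon_c\subset\frt_\RR$ is the affine span of a facet; we put $M_c=G_x$ for generic $x\in\epsilon_c$;
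\item $B_c\supset T$ is a Borel subgroup of $M_c$;
\item $F_c$ is the class of a simple cuspidal sheaf, with complex coefficients, on the nilpotent cone of $M_c$.
\end{itemize}
Put $Y_c=X_*(Z(M_c)^\circ)$ and $\frz_c=Y_c\otimes\CC$. Let $\Lambda_c$ be the exterior algebra of $Y_c$ over $\ZZ$, with $Y_c$ in degree $-1$. Let $\tW_c$ be the stabilizer of $c$, and for $x\in\epsilon_c$ put $W_{c,x}=W_x\cap\tW_c$. In the graded category of $\tW$-equivariant families of graded $\Lambda_c$-modules, consider the objects
$$\bP_{c,x}=\ind_{W_{c,x}}^{\tW}\Lambda_c .$$
The full subcategory $\bS_G$ on them is the \emph{graded affine Schur category}. It has finitely many isomorphism classes of objects, so we also view it as a graded algebra. We give it the zero differential.

A prime is \emph{pretty good} \cite{Her} if it is good for $G$ and divides neither $|\pi_0Z(G)|$ nor $|\pi_1(G)_{\rm tors}|$. Let $N$ be the product of the remaining primes. Call a principal ideal domain $\OO\subset\CC$ \emph{admissible} if it contains $1/N$ and all $N$-th roots of its units. Examples are $\overline\QQ$, the strict henselization of $\ZZ_{(\ell)}$ for $\ell\nmid N$, and $\ZZ$ when $N=1$.

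\begin{thm}\label{main}
Let $k$ be a commutative algebra over an admissible ring, for instance an algebraically closed field of pretty good characteristic. There is an equivalence of dg categories
$$\LL_G:\Ch(G/G;k)\simeq(\bS_G\otimes k)\modu .$$
It takes the perverse $t$-structure to the standard one, and constructible objects correspond to modules which are perfect over $k$.
\end{thm}

\begin{eg}
For $G=GL_n$ and any commutative ring $k$, with $\varepsilon$ of degree $-1$ and square zero,
$$\Ch(G/G;k)\simeq\Bigl(\bigl(\Mat_n(\ZZ[t^{\pm1},\varepsilon])^{\otimes n}\bigr)^{S_n}\otimes k\Bigr)\modu .$$
This is a generalized Schur algebra in the sense of \cite{EK}.
\end{eg}

\begin{rmk}
If $|W|$ is invertible in $k$, then $\bP_{c,x}$ becomes a summand of $\ind_1^{\tW}\Lambda_c$, and the right hand side of Theorem~\ref{main} is $(\prod_c(\Lambda_c\otimes k)\modu)^{\tW}$. For $k=\CC$ this is the equivalence in the main theorem of \cite{Li2}.
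\end{rmk}

Let $P$ be a parabolic subgroup with Levi factor $L\supset T$. Induction from $\tW_L$ to $\tW$ defines a functor $\ind:\bS_L\to\bS_G$.

\begin{thm}\label{parabolic}
The functors $\Ind_{L\subset P}^G$ and $\Res_{L\subset P}^G$ are $t$-exact. For a suitable choice of $\LL_L$ there are natural isomorphisms of graded modules
$$H^*(\LL_L\Res_{L\subset P}^GF)\simeq H^*(\LL_GF)\circ\ind .$$
In particular, on perverse sheaves the two functors are extension and restriction of scalars along $\ind$.
\end{thm}

One would like to remove the condition on the coefficients, and to lift Theorem~\ref{parabolic} to dg functors, as in \cite{Li2} for $k=\CC$. Neither is possible.

\begin{thm}\label{sharp}
Let $\OO\subset\CC$ be a discrete valuation ring of residue characteristic $\ell$ containing the $\ell$-th roots of unity.
\begin{enumerate}
\item If $\ell$ is bad or divides $|\pi_0Z(G)|$, the principal block of $\Ch(G/G;\CC)$ does not come from a direct factor of $\Ch(G/G;\OO)$.
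\item Let $\ell=2$ and let $G$ be the image of the tensor product map $GL_2^3\to GL_8$, so that only the condition on $\pi_1(G)$ fails. There is no $t$-exact equivalence $\Ch(G/G;\OO)\simeq(\bS_G\otimes\OO)\modu$.
\item Let $G=GL_2$ and let $k$ be a field of characteristic $2$. No pair of equivalences $\LL_G,\LL_T$ identifies the dg functor $\Res_{T\subset B}^G$ with restriction along $\ind$.
\end{enumerate}
\end{thm}

We do not describe the category at the excluded primes. Nor do we classify the cases in which Theorem~\ref{main} survives when only the condition on $\pi_1(G)$ fails.

\subsection{Ideas and strategies}
Following Li--Nadler \cite{LN} and Li \cite{Li2}, we glue $\Ch(G/G)$ from categories of character sheaves on Lie algebras. Two steps of Li's argument break down integrally.

First, objects induced from the cuspidal sheaves $F_c$ no longer generate. We add, for each Levi subgroup and each generalized Springer series, the object corepresenting the stalk on the largest orbit of the series. This produces a Schur algebra, as in Mautner's description of perverse sheaves on the nilpotent cone of $GL_n$ \cite{Ma}. We need a block decomposition on the nilpotent cone. Over fields it is deduced from Mautner's cleanness conjecture in \cite[Theorem 1.6]{AHJR}; we prove the version we need directly.

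Second, weights no longer give formality, because the numbers $q^i-1$ need not be units. Our replacement is that \emph{the Hochschild cohomology of $\bS_G[1/N]$ is torsion-free} (Appendix~\ref{app}). The obstructions to formality lie in this group. They vanish over $\CC$ by \cite{Li1}, so they vanish integrally.

\section{Preliminaries on coefficients and formality}

\subsection{Pretty good primes}

\begin{lem}\label{primes}
Let $\ell\nmid N$.
\begin{enumerate}
\item The prime $\ell$ is pretty good for each $G_x$. It does not divide the order of the component group $A(e)$ of the centralizer in $G_x$ of a nilpotent element $e$.
\item The sum of $Y_c$ and the coroot lattice of $M_c$ has index prime to $\ell$ in $X_*(T)$.
\item The coinvariants of $Y_c$ and of $Y_c^*$ under any subgroup of $\tW_c$ have no $\ell$-torsion.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[2.11, 2.12]{Her}, $\ell$ is pretty good if and only if $X^*(T)/\ZZ\Phi'$ and $X_*(T)/\ZZ\Phi'^\vee$ have no $\ell$-torsion for every set of roots $\Phi'$. This and \cite[Lemma 2.1]{AHJR} give (1).

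A cuspidal sheaf for $SL_d$ has faithful central character \cite[10.3]{Lu}. So if $M_c$ has a factor of type $A_{d-1}$, then $d$ divides $|\pi_0Z(M_c)|$. The connection indices of the other factors involve only bad primes. This gives (2).

Let $U\subset W$, and let $s\in T^U$ have $\ell$-power order. By Steinberg's theorem $Z_G(s)$ is connected. Hence $s\in(\bigcap_{\alpha(s)=1}\ker\alpha)^\circ\subset(T^U)^\circ$, so $X^*(T)_U=X^*(T^U)$ has no $\ell$-torsion. The dual group gives the same for $X_*(T)_U$. Now (3) follows from (2).
\end{proof}

\subsection{A formality criterion}
Hochschild cohomology of a graded algebra is always taken in the bigraded sense. The next lemma combines two known principles: formality descends from the generic fibre when the obstruction groups are torsion-free (\cite{Ka}, \cite[Proposition 3.4]{BB}), and it passes to module retracts in characteristic zero \cite{MSZ,Em}.

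\begin{lem}\label{formality}
Let $\OO\subset\CC$ be a principal ideal domain, and let $A$ be a dg $\OO$-algebra with free cohomology $H$. Suppose that $\HH^*(H)\to\HH^*(H\otimes\CC)$ is injective. Suppose that there is a map from $A\otimes\CC$ to a formal dg algebra $A'$ which has a retraction in the derived category of $A\otimes\CC$-bimodules. Then $A$ is formal.
\end{lem}

\begin{proof}
Choose a strictly unital minimal model $(H,m_2,m_3,\dots)$. The degree operator is a derivation of $H^*(A')\simeq A'$. Composing it with the given map and the retraction yields an $A_\infty$-derivation $D_1+D_2+\cdots$ of $A\otimes\CC$, in which $D_1$ is the degree operator.

Suppose $m_i=0$ for $2<i<n$. The derivation equation in arity $n$ reads $(n-2)m_n=\pm[m_2,D_{n-1}]$. So the cocycle $m_n$ is a coboundary over $\CC$, hence over $\OO$. An $A_\infty$-isomorphism $\id+f_{n-1}$ then removes it. The composite of these isomorphisms converges arity by arity.
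\end{proof}

\section{Integral character sheaves on Lie algebras}\label{local}

In this section and the next, coefficients are in an admissible ring $\OO$, and we omit $\otimes\OO$. Fix $x\in\frt_\RR$ and put $H=G_x$, $\frC_H=\{c:x\in\epsilon_c\}$ and $W_{H,c}=W_{c,x}$. Levi subgroups contain $T$, so they are again of this form. Let $\sC_H$ be the category of sheaves on $\frh/H$ with nilpotent singular support. We call an object $P$ \emph{projective} if $\RHom(P,-)$ preserves colimits and is $t$-exact. The plan is:
\begin{itemize}
\item Section~\ref{s:res}: induction and restriction;
\item Sections~\ref{s:blocks} and \ref{s:proj}: blocks and projective generators;
\item Section~\ref{s:H}: the graded category of projectives.
\end{itemize}

\subsection{Restriction to a neighbourhood}\label{s:res}
The Fourier--Sato transform is a $t$-exact equivalence of $\sC_H$ with the category of all sheaves on $\cN_H/H$. It commutes with the functors $\Ind=p_!q^*$, $q_*p^!$ and $q_!p^*$ attached to a parabolic correspondence $\frl/L\xleftarrow{q}\mathfrak p/P\xrightarrow{p}\frh/H$; see \cite[3.7, 5.5.5, 10.3.18]{KS} and \cite[\S4]{Mi}. In particular these functors preserve nilpotent singular support.

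Objects of $\sC_H$ are conic and constant along the centre. So restriction to the elements whose semisimple part is conjugate into a small ball about a central point is an equivalence \cite[Proposition 4.8]{LN}. For $y\in\frt$ with centralizer $H^y$, pullback along $\frh^y/H^y\to\frh/H$ near $y$ therefore defines a $t$-exact functor $\rho_y:\sC_H\to\sC_{H^y}$.

\begin{lem}\label{mackey}
Let $L=H^y$. With any coefficients:
\begin{enumerate}
\item $\Res:=\rho_y$ is isomorphic to $q_*p^!$ and to $q_!p^*$. Hence $\Ind$ is both left and right adjoint to $\Res$, and is $t$-exact.
\item For $u\in\frt$ we have $\rho_u\Ind F=\bigoplus w^{-1}_*\Ind_{L^{wu}}^{H^{wu}}\rho_{wu}F$, where $wu$ runs over representatives of the $W_L$-orbits in $W_Hu$.
\end{enumerate}
\end{lem}

\begin{proof}
Over the open set $\frl^{\rm reg}$ where $\frl/L\to\frh/H$ is \'etale, $q$ is an isomorphism. So the three functors in (1) agree near $y$, and therefore everywhere. For (2), the preimage under $p$ of a small neighbourhood of $u$ is the disjoint union of the parabolic correspondences for $L^{wu}\subset H^{wu}$ near the points $wu$.
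\end{proof}

\subsection{Blocks}\label{s:blocks}
By Lemma~\ref{primes}(1), each $\OO[A(e)]$ is a product of matrix algebras over $\OO$. So each \emph{pair} $(O,\cL)$, consisting of a nilpotent orbit and an irreducible equivariant complex local system, has a unique $\OO$-form. We regard its extension by zero $j_!\cL$ as an object of $\sC_H$ by Fourier transform. We use the following facts with complex coefficients \cite[6.5, 8.3, 9.2, 9.5, \S\S10--15]{Lu}, \cite{Mi}.
\begin{enumerate}
\item[(L1)] The pairs are partitioned into series indexed by $\frC_H/W_H$, and $\frC_L/W_L\to\frC_H/W_H$ is injective for a Levi subgroup $L$. The group $W_{H,c}=N_H(M_c)/M_c$ is a reflection group on $\frz_c$ whose fixed space is the centre of $\frh$.
\item[(L2)] The simple perverse sheaves of the series $c$ correspond to the irreducible representations of $W_{H,c}$, compatibly with induction and restriction. The trivial representation gives the \emph{top pair}. Its orbit is induced from the cuspidal one, and its closure contains all orbits of the series.
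\item[(L3)] For a simply-connected simple group, a cuspidal pair is determined by its central character. In type $A$, so is a series, and it has at most one local system on each orbit. A prime good for $H$ is good for $W_{H,c}$.
\end{enumerate}
Let $\sC_{H,c}$ be generated under colimits and shifts by the $j_!\cL$ of the series $c$. Call $c$ \emph{basic} if $M_c$ contains every simple factor of $H$ not of type $A$.

\begin{prop}\label{blocks}
We have $\sC_H=\prod_{c\in\frC_H/W_H}\sC_{H,c}$. If $c$ is not basic, the restrictions to proper Levi subgroups are jointly conservative on $\sC_{H,c}$.
\end{prop}

\begin{proof}
We use induction on $\dim H$. Let $L=H^y\supset M_c$ be proper, and let $e_c$ be the projection of $\sC_L$ onto $\sC_{L,c}$. The two adjunctions give an endomorphism
$$z_{L,c}:\id\longrightarrow\Ind e_c\Res\longrightarrow\id .$$
Let $F$ be a simple perverse object with complex coefficients. If its series is not $c$, then $z_{L,c}$ kills it. If its series is $c$, we claim that $z_{L,c}$ acts by $d=[W_{H,c}:W_{L,c}]$.

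Over $\frl^{\rm reg}$, the isomorphism $q_!p^*F\simeq q_*p^!F$ is an automorphism of $F$ which is the identity near $y$. The set of $u\in\frz_c$ with $H^u=M_c$ is connected, has $y$ in its closure, and $\rho_uF\neq0$ is locally constant on it. So the automorphism is the identity on all these $\rho_uF$. By Lemma~\ref{mackey}(2) and (L1), $\rho_u\Ind\Res F$ is a sum of $d$ copies of $\rho_uF$. The unit is the diagonal and the counit is the sum. This proves the claim. Since $\Hom(j_!\cL,j_!\cL)=\OO$, the element $z_{L,c}$ acts on the objects $j_!\cL$ by the same scalars.

Suppose $c$ is not basic, and let $\ell\nmid N$. Let $\frh_1$ be a simple factor, not of type $A$, which is not contained in the Lie algebra of $M_c$. Then $Y_1=Y_c\cap\frh_1$ is nonzero, and is an equivariant summand of $Y_c$ locally at $\ell$. A Sylow $\ell$-subgroup of $W_{H,c}$ has nonzero coinvariants on $Y_1/\ell$. By Lemma~\ref{primes}(3) it fixes a nonzero $y\in Y_1$, and for $L=H^y$ the index $d$ is prime to $\ell$. So some $\OO$-linear combination $z_c$ of the $z_{L,c}$ acts by $1$ on the generators of $\sC_{H,c}$, and by $0$ on the other generators. It is invertible on $\sC_{H,c}$, which gives the second assertion.

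By (L3), distinct basic series have distinct characters of $\pi_0Z(H)$, a group of invertible order. Thus for any two series $c\ne c'$ some endomorphism of the identity functor kills the generators of $\sC_{H,c}$ and is invertible on $\sC_{H,c'}$. The subcategories are therefore orthogonal. They generate $\sC_H$, by the filtration by orbits.
\end{proof}

\subsection{Projective generators}\label{s:proj}
The top orbit of a series is distinguished, because it is induced from a distinguished orbit. Indeed, let $e$ be generic in $O_c+\mathfrak u$, where $O_c$ is the cuspidal orbit and $\mathfrak u$ the nilradical of a parabolic with Levi factor $M_c$. A torus centralizing $e$ lies in this parabolic, and may be conjugated into $Z(M_c)$. On each of its nonzero weight spaces in $\mathfrak u$, the operator $\operatorname{ad}e$ is surjective and nilpotent. So the torus is central.

Let $\mu_c^H$ be the functor which projects to $\sC_{H,c}$ and takes the multiplicity space of the top local system in the stalk of the Fourier transform, with the perverse shift. It is $t$-exact and preserves colimits. It is corepresented by the extension by zero of a summand of the universal local system on the top orbit. Call this projective object $P_c^H$, and put $P_c=P_c^{M_c}$. Since the orbit is distinguished, the action of the centre gives
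\begin{equation}\label{end}
H^*\REnd(P_c^H)=H_{-*}(Z(H)^\circ),\qquad H^*\REnd(P_c)=\Lambda_c .
\end{equation}

\begin{prop}\label{generators}
If $M_c\subset L$, then $\Res P_c^H\simeq P_c^L$. The projective objects $\Ind_L^HP_c^L$ generate $\sC_H$.
\end{prop}

\begin{proof}
The object $\Res P_c^H$ is projective and corepresents $\mu_c^H\circ\Ind$. On the intermediate extension of the $\OO$-form of a pair for $L$, this functor has torsion-free value. By (L2) the rank is $1$ for the top pair of $c$, and $0$ for the other pairs. The latter generate $\ker\mu_c^L$. So $\Res P_c^H$ lies in the subcategory generated by $P_c^L$. It corresponds to a projective, hence free, module over $\REnd(P_c^L)$, of rank one.

Let $F\in\sC_{H,c}$ be right orthogonal to all the stated objects. By induction its proper restrictions vanish. If $c$ is not basic, then $F=0$ by Proposition~\ref{blocks}. Let $c$ be basic. Since $F$ is supported on the sum of the centre and $\cN_H$, all covectors in the singular support of its Fourier transform lie in that set. So an orbit open in the support of the Fourier transform is distinguished. It is then regular in each factor of type $A$, and so it is the top orbit. By (L3) this contradicts $\mu_c^HF=0$, unless $F=0$.
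\end{proof}

\subsection{The graded category of projectives}\label{s:H}
For $F\in\sC_H$, the $\Lambda_c$-modules $H^*\RHom(P_c,\rho_uF)$ form a local system on $\{u\in\frz_c:H^u=M_c\}$. It is constant for $F=\Ind P_c$, by Lemma~\ref{mackey}(2). By adjunction every class comes from a shift of this object, so it is constant for all $F$. Denote its value by $\bH_c(F)$. An element $w\in W_H$, together with an isomorphism $w_*P_c\simeq P_{wc}$, gives a map $\bH_c(F)\to\bH_{wc}(F)$. We now fix these isomorphisms.

The group $W_c^\aff=\tW_c\cap W^\aff$ acts freely on the set of open facets of $\epsilon_c$. By (L1) it contains a reflection in each wall. So it is an affine reflection group on $\epsilon_c$, with point stabilizers $W_{c,x}$.

\begin{lem}\label{cocycle}
One can choose isomorphisms $w_*P_c\simeq P_{wc}$ in the homotopy category, for $w\in\tW$ and $c\in\tC_G$, compatibly with composition, so that each $W_{c,x}$ acts trivially on the degree zero part $\OO$ of $\bH_c(P_c^{G_x})$.
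\end{lem}

\begin{proof}
We must split a central extension of $\tW_c$ by $\OO^\times$, with prescribed splittings over the $W_{c,x}$. These are compatible with conjugation, and with inclusions by Proposition~\ref{generators}. By the Coxeter presentation they extend to $W_c^\aff$. The extension then descends to $\Omega_c=\tW_c/W_c^\aff\subset\pi_1(G)$. As $\OO^\times$ is $N$-divisible, it suffices to show that this last extension is commutative.

Identify $\Omega_c$ with the stabilizer in $\tW_c$ of an open facet of $\epsilon_c$. It preserves the alcove determined by this facet and $B_c$. Commutators can be computed from the action on $F_c$, one simply-connected simple factor at a time. In a factor, the image of $\Omega_c$ is cyclic unless the type is $D_n$ and the image is the Klein group.

In that case the symmetry of the affine diagram shows that $M_c$ has image $SO_{2a}\times SO_{2a}\times\prod GL_{n_i}$ in $SO_{2n}$, with $a\ge1$. Some element of $\Omega_c$ acts by an outer automorphism on each $SO_{2a}$. It fixes the central character of $F_c$, so $F_c$ descends to this image. Hence all $n_i=1$ and $F_c=F_0\boxtimes F_0$. Since the groups $A(e)$ for $O_{2a}$ are abelian, $F_0$ is $O_{2a}$-equivariant and $F_c$ is $O_{2a}\wr S_2$-equivariant. So the commutators are trivial.
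\end{proof}

Now $\bH=(\bH_c)$ takes $\sC_H$ to $W_H$-equivariant families of graded modules, and commutes with restriction. By Lemma~\ref{mackey}(2), the unit gives $\ind\circ\bH\simeq\bH\circ\Ind$, since the terms with $L^{wu}\ne H^{wu}$ have no cuspidal component.

\begin{prop}\label{localschur}
The functor $\bH$ is fully faithful on the graded category of projectives of $\sC_H$. It sends $\Ind_L^HP_c^L$ to $\ind_{W_{L,c}}^{W_H}\Lambda_c$.
\end{prop}

\begin{proof}
By adjunction and Proposition~\ref{generators}, it suffices to treat the map
$$H^*\RHom(P_c^H,\Ind P_c^L)\longrightarrow\bigl(\ind_{W_{L,c}}^{W_{H,c}}\Lambda_c\bigr)^{W_{H,c}}=\Lambda_c^{W_{L,c}} .$$
The other adjunction identifies its source with $H^*\REnd(P_c^L)$. By \eqref{end}, restriction to $M_c$ is injective on this algebra modulo every prime of $\OO$. So our map is injective modulo every prime. Both sides have rank $2^{\dim Z(L)}$, because the invariants of a real reflection group in the exterior algebra form the exterior algebra of its fixed space.
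\end{proof}

\section{Schur description of character sheaves on reductive groups}

We glue the local categories in Section~\ref{s:glue}, compute the cohomology of the global generators in Section~\ref{s:coh}, and prove Theorems~\ref{main} and \ref{parabolic} in Section~\ref{s:match}.

\subsection{The gluing diagram}\label{s:glue}
Let $\frF$ be the category whose objects are the facets of $\frt_\RR$, a morphism $I\to J$ being a coset $wW_I\subset\tW$ with $w(I)\subset\overline J$. The exponential charts over the stars of the facets are \'etale over $G/G$ and satisfy descent along $\frF$; see \cite[Theorem 5.40]{LN} and \cite[\S4.2]{Li2}. This statement about stacks does not involve coefficients. Together with conicity it gives
\begin{equation}\label{limit}
\Ch(G/G)\simeq\lim_{I\in\frF}\sC_{G_I}.
\end{equation}
The transition functors are conjugations followed by functors $\rho_y$. The projection $r_x$ to $\sC_{G_x}$ is restriction to a neighbourhood of $e^{2\pi ix}$. The $r_x$ are $t$-exact and jointly conservative, and they preserve limits and colimits. Applying their left adjoints to the $P_c^{G_x}$ therefore gives projective generators $Q_{c,x}$ of $\Ch(G/G)$.

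In these charts, $\Res_{L\subset P}^G$ is parabolic restriction from $G_x$ to $L_x$ \cite[\S4.2]{Li2}. As in Lemma~\ref{mackey}(2), $\Ind_{L\subset P}^G$ is a finite sum of Lie algebra inductions. So both are $t$-exact, with any coefficients.

For $F\in\Ch(G/G)$, the modules $H^*\RHom(P_c,r_uF)$ form a local system on the complement of the walls in the complexification of $\epsilon_c$. Its local monodromies are trivial by Section~\ref{s:H}, so it is constant. This defines a functor $\bH$ to $\tW$-equivariant families, compatible with the local ones.

\subsection{Cohomology of the generators}\label{s:coh}
Fix $c$, and put $\Gamma=\tW_c$ and $\cF=\{W_{c,x}:x\in\epsilon_c\}$. This family is closed under conjugation. It is closed under intersection, as one sees from a generic point of a segment. For $\Delta\subset\Gamma$, let $\bS(\Delta)$ be the graded category of summands of finite sums of the modules $\ind_V^\Delta\Lambda_c$, with $V\in\cF$ and $V\subset\Delta$. Thus $\bS(\Gamma)$ is Morita equivalent to the factor of $\bS_G$ indexed by $c$.

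\begin{lem}\label{descent}
Restriction gives $\bS(\Gamma)\modu\simeq\lim_I\bS(W_{c,I})\modu$, compatibly with the gradings. Here $I$ runs over the category of facets of $\epsilon_c$ modulo $\Gamma$, defined like $\frF$.
\end{lem}

\begin{proof}
Extend $\Gamma/V\mapsto\bS(V)\modu$ to disjoint unions of orbits by taking products. Put $Z=\coprod_{V\in\cF}\Gamma/V$. Restriction to $Z$ is conservative and preserves colimits. Mackey's formula on representable modules gives the Beck--Chevalley condition for the \v Cech nerve $Z^{\bullet+1}$. By \cite[Corollary 4.7.5.3]{HA}, $\bS(\Gamma)\modu$ is the limit over this nerve.

Both $|Z^{\bullet+1}|$ and $\epsilon_c$ have contractible $V$-fixed sets for all $V\in\cF$. By Quillen's Theorem A, the two limits therefore agree with the limit over the category of orbits $\Gamma/V$, $V\in\cF$.
\end{proof}

\begin{prop}\label{cohomology}
The functor $\bH$ sends $Q_{c,x}$ to $\bP_{c,x}$, and induces isomorphisms $H^*\RHom(Q_{c,x},Q_{c',x'})\simeq\Hom^*(\bP_{c,x},\bP_{c',x'})$.
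\end{prop}

\begin{proof}
Let $\mathscr P_I\subset\sC_{G_I}$ be the dg category of projectives. Its Hom complexes lie in degrees $\le0$. Passing to left adjoints in \eqref{limit} identifies $\Ch(G/G)$ with modules over the homotopy colimit of the $\mathscr P_I$.

Filter all Hom complexes by $\mathrm{Fil}^n=\tau^{\le-n}$, and form the colimit among categories enriched in filtered complexes with $\mathrm{Fil}^n$ in degrees $\le-n$. Such filtered complexes are closed under colimits and tensor products. Forgetting the filtration and taking the associated graded are monoidal left adjoints, so they commute with this colimit.

By Proposition~\ref{localschur}, $\bH$ identifies the associated graded diagram with the diagram of the categories $\bS(W_{c,I})$. This is an identification of diagrams of ordinary graded categories, because $\bH$ is defined by evaluation at points of the charts. By Lemma~\ref{descent}, the associated graded of the colimit has the Hom spaces of $\bS_G$. In particular $\mathrm{gr}^n$ is concentrated in degree $-n$. So the filtration on the colimit is again the canonical one, and its cohomology category is $\bS_G$.

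The units of adjunction give maps $\bP_{c,x}\to\bH(Q_{c,x})$, natural for this identification. They are isomorphisms, since $\bH_{c'}=H^*\RHom(Q_{c',x'},-)$ for generic $x'\in\epsilon_{c'}$.
\end{proof}

\subsection{Formality and matching the functors}\label{s:match}
We use \cite[Theorem 1.4, Corollary 1.8]{Li1} in the following form. For $G$ simple and simply-connected, $\Ch(G/G;\CC)\simeq B\modu$, where $B=\prod_{c\in\tC_G/\tW}\CC[\tW_c]\#\Lambda_c$, and constructible perverse sheaves correspond to finite dimensional $H^0(B)$-modules.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Q$ be the sum of representatives of the $Q_{c,x}$, and put $A=\REnd(Q)$. Then $\RHom(Q,-)$ is a $t$-exact equivalence $\Ch(G/G;\OO)\simeq A\modu$, and $H^*(A)=\bS_G\otimes\OO$ is free over $\OO$. We check the hypotheses of Lemma~\ref{formality}.

The algebra $\bS_G$ is finite over a finitely generated central subring, so its Hochschild cohomology commutes with flat base change. Theorem~\ref{torsionfree} below gives the required injectivity.

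Now take complex coefficients. For $G$ simple and simply-connected, a projective object corresponds to a perfect $B$-module whose Ext groups into all simple $H^0(B)$-modules lie in degree zero. Such a module is a summand of a free one, so its endomorphism algebra is formal. The same is clear for a torus. It follows for products of such groups, by \eqref{limit} and the K\"unneth formula. In general, choose an isogeny $\pi:G'\to G$ from such a product. Then $\pi^*Q$ is projective, because $\pi_*$ is $t$-exact and preserves colimits. As $\id$ is a summand of $\pi_*\pi^*$, the map $A\otimes\CC\to\REnd(\pi^*Q)$ has a bimodule retraction.

So $A$ is formal. Passing to $k$-module objects on both sides gives $\LL_G$. Finally, the costalks on $\cN_{G_x}/G_x$ are corepresented by compact generators. So $r_xF$ is constructible if and only if its Hom complexes from all compact objects are perfect, and it is enough to test the generators of Proposition~\ref{generators}.
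\end{proof}

\begin{proof}[Proof of Theorem~\ref{parabolic}]
Exactness was shown in Section~\ref{s:glue}. For $L$, use the restriction of the choices made in Lemma~\ref{cocycle}. Over the locus where $L/L\to G/G$ is \'etale, $\Res_{L\subset P}^G$ is pullback. Hence $\bH\circ\Res=\res\circ\bH$, and $r_x\circ\Res=r_x$ whenever $G_x=L_x$.

Every facet for $L$ contains such a point $x$, and for it $\Ind Q^L_{c,x}=Q^G_{c,x}$. So the natural map $\ind\circ\bH\to\bH\circ\Ind$ is an isomorphism on generators. By Proposition~\ref{cohomology}, $\Ind$ induces $\ind:\bS_L\to\bS_G$ on cohomology. The result follows by adjunction.
\end{proof}

\section{Sharpness}

We prove the three parts of Theorem~\ref{sharp}.

\subsection{Bad primes and the centre}
Under the hypothesis of (1), $\ell$ divides $|\pi_0Z(G_x)|$ for some vertex $x$. Choose $M=G_x$ minimal with this property, now allowing any $x\in\frt_\RR$. Let $\chi$ be a character of $\pi_0Z(M)$ of order $\ell$. Write a lift of $\chi$ in terms of the simple roots of $M$. By minimality no coefficient is an integer. The tables of fundamental weights then show that $M$ has type $A_{\ell-1}^r$ and that $\chi$ is nontrivial on the centre of each factor. So $\chi$ defines a cuspidal local system on the regular orbit.

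Let $F$ be its intermediate extension over $\OO$. The proper restrictions of $F$ are torsion-free and vanish over $\CC$, so they vanish. All the groups $A(e)$ are $\ell$-groups, and each orbit closure has a resolution $T^*(M/P)$. So over the residue field the constructible category of $\cN_M/M$ is generated by the skyscraper $\delta_0$ and properly induced objects. Hence $\RHom(F,\delta_0)\ne0$. By conicity, $R\Gamma(\cN_M/M,F)\neq0$.

Put $L=Z_G(Z(M)^\circ)$. Push $\OO\boxtimes F$ forward along the finite map $(Z(M)^\circ\times\cN_M)/M\to L/L$ given by $(z,n)\mapsto e^{2\pi ix}ze^n$, and induce to $G$. Up to shift, we obtain a torsion-free perverse character sheaf $F'$, whose complexification has no principal component. Yet $\RHom(\OO_{G/G},F')=R\Gamma(Z(M)^\circ)\otimes R\Gamma(\cN_M/M,F)$ is nonzero. If the principal block split off over $\OO$, these two torsion-free objects would lie in complementary factors. This proves (1). \qed

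\subsection{The fundamental group}
For the group in (2), all $G_x$ have type $A$, all $A(e)$ are trivial, and the only cuspidal datum is $T$. Lemma~\ref{cocycle} is evident here, and the rest of Sections~\ref{local}, \ref{s:glue} and \ref{s:coh} applies unchanged.

Let $t$ be the image of $\operatorname{diag}(1,-1)$ taken in all three factors. Then $Z_G(t)=T\rtimes\Omega$, where $\Omega\subset W=\langle s_1,s_2,s_3\rangle$ is the even subgroup. The stalk at $t$ is corepresented by a projective object, with endomorphism algebra $A$. Put $Y=X_*(T)$. Then $H^*(A)=\bigwedge Y\rtimes\tW$, and there is a map $C_*(T\rtimes\Omega)\to A$. A $t$-exact equivalence as in (2) would make $A$ formal.

Let $v\in H^2(\Omega,\Hom(Y,\bigwedge^2Y))$ be the Postnikov invariant linking $H_1$ and $H_2$ in the complex of $\Omega$-modules $C_*(T)$; compare \cite{CV}. If $A$ is formal, $\OO[\Omega]\to A$ becomes an $A_\infty$-map $(f_1,f_2,\dots)$ to $H^*(A)$. The corresponding invariant of the conjugation action on $A$ is the graded commutator with $f_2(g,h)f_1(gh)^{-1}$. Restrict it to $Y$ and project to the component of $1\in\tW$. Since $\bigwedge Y$ is graded commutative, we get $v=0$. It remains to show that $v\ne0$, and we may do so over $\ZZ$.

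Let $a_i,b_i$ be the standard cocharacters of $GL_2^3$, and put $\kappa_i=a_i+b_i$. In $Y$ the $\kappa_i$ are identified to one element $\kappa$. Let $\beta_i\in H^1(\Omega,\bigwedge^2Y)$ be the Bockstein of $a_i\wedge\kappa\bmod2$. The $\beta_i$ are independent over $\ZZ/2$, since $(\bigwedge^2Y)^\Omega=0$.

The product cell structure splits $C_*((S^1)^6)$ equivariantly. If $v=0$, choose a splitting of $C_*(T)$ in degrees $1,2$ as well. Equivariant maps of these tori then have components in $\Ext^1_\Omega(H_1,H_2)$. For the diagonal circle $\kappa_i$ this component maps to $\beta_i$, as one sees from the two triangles of the square $a_i\times b_i$. The component of $(S^1)^6\to T$, evaluated on $\kappa_i$, is a corestriction from the stabilizer $\Omega_i$ of $a_i$. Since the circle $\kappa_1-\kappa_2$ maps to a point, $\beta_1-\beta_2$ is a sum of such corestrictions.

As a module for $\Omega_1=\langle s_2s_3\rangle$, $\bigwedge^2Y$ is the sum of a free module and two sign modules, spanned by $a_2\wedge\kappa$ and $a_1\wedge(a_3-a_2)$. Their norms modulo $2$ are $0$ and $(a_1+a_2+a_3)\wedge\kappa$. By symmetry, all the corestrictions lie in $\{0,\beta_1+\beta_2+\beta_3\}$. This contradiction proves (2). \qed

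\subsection{Parabolic restriction}
Suppose equivalences as in (3) exist, and let $s$ be the reflection. On both sides the cone of the unit $\id\to\Res\Ind$ is the functor $s$; geometrically this is the Bruhat decomposition. So $\LL_T$ commutes with $s$.

Use the Koszul duality of Lemma~\ref{koszul}, which commutes with restriction to $T$. Take the module attached to the point $t=1$, $x=0$, and resolve it in both variables as in that lemma. We obtain an $\bS_G\otimes k$-module $F$ for which
$$\Ext^*(F,F)\longrightarrow D:=\Ext^*(\Res F,\Res F)$$
is, up to regrading, the pullback $H^*(\Sym^2\Sigma;k)\to H^*(\Sigma^2;k)$, where $\Sigma=(S^1)^2$. The quotient map has degree $2$. So the projection $\tau:D\to H^4(\Sigma^2;k)=k$ vanishes on the image. It is also $s$-invariant.

The tautological automorphism $\theta$ of a sheaf on an inertia stack commutes with parabolic restriction. So its value on $\Res F$ satisfies $\tau(\theta)=0$. On the other hand, $\HH^*(\Ch(T/T))=k[t_i^{\pm1},x_i]\otimes\bigwedge(\varepsilon_i,\eta_i)$, where $\varepsilon_i\in H_1(T)$ and $\eta_i\in H^1(T)$ for $i=1,2$. In it $\theta=(1+u)(1+su)$, with $u=\varepsilon_1\eta_1$. This ring maps equivariantly onto the exterior algebra $D$, so the images of the $\varepsilon_i,\eta_i$ generate $D$. Therefore
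$$\tau(\theta)=2\tau(u)+\tau(\varepsilon_1\eta_1\varepsilon_2\eta_2)\neq0 .$$
This proves (3). \qed

\appendix
\section{Hochschild cohomology of graded affine Schur algebras}\label{app}

Fix $\ell\nmid N$ and work over $R=\ZZ_{(\ell)}$. We keep the notation $\Gamma,\cF,\bS(\Delta)$ of Section~\ref{s:coh}.

\subsection{Reduction to wreath products}

\begin{thm}\label{torsionfree}
The $R$-module $\HH^*(\bS(\Gamma))$ is torsion-free.
\end{thm}

The proof occupies this appendix. Let $X\subset\Gamma$ be the kernel of the action on $Y_c$. It embeds in $\pi_1(Z_G(\frz_c))$, because an element of the kernel of this map lies in the Weyl group of $M_c$ and fixes $B_c$. By Lemma~\ref{primes}(2), $Y_c$ has index prime to $\ell$ in the abelian group $X$. For the same reason, the image $\overline W$ of $W_c^\aff$ has index prime to $\ell$ in $\Gamma/X$.

The group $\overline W$ is isomorphic to $W_{c,x}$ for a special point $x$, so $\ell$ is good for it by (L3). An irreducible Weyl group for which $\ell$ is good has a proper parabolic subgroup of index prime to $\ell$, unless it is some $S_{\ell^a}$. (Use a Young subgroup in type $A$, $S_n$ in types $B_n,D_n$, the trivial group in $G_2,F_4$, and $D_5\subset E_6$, $A_6\subset E_7$, $E_7\subset E_8$.) So the smallest parabolic subgroup containing a given $\ell$-subgroup of $\overline W$ is a product of groups $S_{\ell^a}$.

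For an endofunctor $\Phi$ of $\bS(\Delta)$, put $h(\Phi)=\Ext^*(\id,\Phi)$, computed in graded bimodules.

\begin{prop}\label{reduction}
The module $\HH^*(\bS(\Gamma))$ is a summand of a finite sum of modules $h(g)$, for groups $\Delta$ and automorphisms $g$ of the following form.
\begin{itemize}
\item $\Delta=(\ZZ^n\rtimes U)\times X_0$, where $U\subset S_n$ is a Young subgroup, $X_0$ is a lattice, and $Y_c\otimes R=(\ZZ^n\oplus X_0)\otimes R$. The members of $\cF$ in $\Delta$ are the conjugates of the Young subgroups of $U$.
\item $g$ is linear and normalizes $U$. It acts on $X_0$ with order prime to $\ell$. On $\ZZ^n$ it is a signed permutation, whose signs are constant on the blocks of $U$, and trivial if $\ell=2$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1.} This iteration is modelled on B\'edard's, familiar from parabolic character sheaves \cite{Lu2}. For a parabolic $U\subset\overline W$, let $\Gamma_U\subset\Gamma$ be its preimage. The family $\cF$ is stable under intersection with $\Gamma_U$. So induction and restriction among $\bS(\Gamma)$ and the $\bS(\Gamma_U)$ are defined and biadjoint. Hence
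$$h(\ind\circ\Psi)=\Ext^*(\res,\Psi)=h(\Psi\circ\ind).$$
Moreover $\id$ is a summand of $\ind\circ\res$ when the index is prime to $\ell$.

These two facts first take us from $\Gamma$ to $\Gamma_{\overline W}$. By Mackey's formula, each endofunctor of $\bS(\Gamma_U)$ that we meet is a sum of functors $\ind\circ g\circ\res_{\Gamma_{U'}}$, with $g\in\Gamma$ and $U'\subset U$ parabolic. If $U'\ne U$, or if $U$ has a proper parabolic subgroup of index prime to $\ell$, the two facts take us to a smaller parabolic. We end with modules $h(g)$, where $g$ normalizes $\Gamma_U$ and $U$ is the smallest parabolic containing its Sylow $\ell$-subgroup $U_\ell$.

\emph{Step 2.} After changing $g$ by an element of $\Gamma_U$, its image in $\Gamma/X$ normalizes $U_\ell$. Write this image as the product of its $\ell$-part $g_\ell\in\overline W$ and its prime-to-$\ell$ part $\gamma$. The smallest parabolic containing $U_\ell$ and $g_\ell$ is $U^+=\prod S_{n_j}$, where the $n_j>1$ are powers of $\ell$. It contains $U$ and is normalized by $\gamma$.

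The reflections of $W_c^\aff$ over $U^+$ generate an affine Weyl group of type $\prod\widetilde A_{n_j-1}$. Let $Q\subset P$ be its translation and coweight lattices, and let $\varpi:X\to P$ be the orthogonal projection. Put $Y=Y_c\otimes R=X\otimes R$. By Lemma~\ref{primes}(3), $Y/Q_R$ is free and $\varpi:Y\to P_R$ is onto.

The action of $\gamma$ on $P$ lifts to $\ZZ^n=\bigoplus\ZZ^{n_j}$ as a signed permutation, with one sign for each block. If $\ell=2$, then $\gamma$ has odd order, and we can reorient the blocks to remove the signs. Now $Y$ and $R^n$ are the fibre products over $P/Q$ of $P_R$ with $Y/Q_R$ and with $R^n/Q_R$, respectively. Over $R[\langle\gamma\rangle]$, the module $R^n/Q_R$ is the projective cover of $P/Q$, and $Y/Q_R$ is projective. So $Y=R^n\oplus Y_0$ equivariantly, with $\varpi(Y_0)=0$.

Choose a $\gamma$-stable lattice $X_0\subset Y_0$. Choose $m$ prime to $\ell$, congruent to $1$ modulo all $n_j$, which kills $X/Y_c$ and maps $\ZZ^n\oplus X_0$ into $Y_c$. Then
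$$f\longmapsto mf-(m-1)\varpi(f)\in Y_c+Q\subset X$$
embeds $\ZZ^n\oplus X_0$ equivariantly as a subgroup $X'\supset Q$ of index prime to $\ell$.

Let $\Delta=X'\rtimes U$ be generated by $X'$ and the reflections over $U$. It is normal in $\Gamma_U$, of index prime to $\ell$. The members of $\cF$ in $\Gamma_U$ are the finite parabolic subgroups of the group generated by these reflections, that is, the $\Delta$-conjugates of Young subgroups. As in Step 1, $h(g)$ is a summand of $\bigoplus_{x\in X/X'}h(xg)$, computed on $\bS(\Delta)$. After an inner automorphism of $\Delta$, each $xg$ preserves the complement $U$, and so is linear.
\end{proof}

\subsection{Koszul duality}
Fix $\Delta,g$ as in Proposition~\ref{reduction}. Define algebras $E$ and $E^0$ like $\bS(\Delta)$, with $\Lambda_c$ replaced by $\Sym(Y^*[-2])$ and by $R$.

For a free $R$-module $V$, put $\D(V)=\D_m(V)=(\Mat_m(V)^{\otimes m})^{S_m}$. Then $S=\D(R)$ is the classical Schur algebra, which is split quasi-hereditary. The $S$-bimodule $\D(V)$ represents the functor $V^{\otimes m}\otimes-$ on Young permutation modules. So it is projective on each side, and $\D(V)\otimes_S\D(V')=\D(V\otimes V')$. Applied termwise, $\D$ preserves simplicial homotopy equivalences.

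Put $B=R[t^{\pm1},x]$. Up to Morita equivalence, $E$ is the tensor product of $R[X_0]\otimes\Sym(Y_0^*)$ and one algebra $\D_m(B)$ for each block of $U$.

The algebra $E$ is perfect as a bimodule. To see this, apply $\D$ to the simplicial bimodule associated with the Koszul resolution of $B$. The normalized complex has length at most $2m$. Its terms are summands of bimodules induced from $S\otimes S^{\rm op}$, which has finite global dimension. The same argument applies to $E^0$.

\begin{lem}\label{koszul}
We have $\REnd_E(E^0)\simeq\bS(\Delta)$ and $h(g)\simeq\HH^*(E,E_g)$.
\end{lem}

\begin{proof}
Evaluation on the object with trivial stabilizer gives an algebra map $\Ext^*_E(E^0,E^0)\to\bS(\Delta)$. By adjunction, Mackey's formula and the K\"unneth formula, it is bijective if
$$\Ext^*_{\D(R[x])}(\underline R,\underline R)\longrightarrow\bigl({\textstyle\bigwedge}R^m\bigr)^{S_m}$$
is bijective, where $\underline R$ is the module of symmetric tensors on $R^m$, with $x=0$. Resolve $R$ by the simplicial module associated with $x:R[x]\to R[x]$, tensor with $R^m$, and take symmetric tensors. This is a projective resolution of $\underline R$. It identifies the map with $H^*(\Sym^mS^1)\to H^*((S^1)^m)^{S_m}$. This is bijective, since multiplication $\Sym^mS^1\to S^1$ is a homotopy equivalence. The group $\Ext^i$ has polynomial weight $-i$, so $\REnd_E(E^0)$ is canonically formal.

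The biduality map for $\RHom_E(-,E^0)$ is an isomorphism on $E^0$. Hence it is an isomorphism on each quotient $E/E^{>n}$, and so, weight by weight, on $E$. Thus each of $E$ and $\bS(\Delta)$ is the derived centralizer of the other on $E^0$. As in \cite{Ke}, both Hochschild groups are then $\Ext^*(E^0,E^0_g)$, computed in $E$-$\bS(\Delta)$-bimodules.
\end{proof}

\subsection{The Calabi--Yau property}

\begin{lem}\label{CY}
Up to regrading, $\HH^*(E,E_g)\simeq\HH_*(E,E_g)$.
\end{lem}

\begin{proof}
Since $E$ is perfect as a bimodule, it suffices to show that $\RHom_{E^e}(E,E^e)$ is a shift of $E$. This is clear for the commutative factor, so let $E=\D(B)$. Put $C=R[t_i^{\pm1}]^{S_m}\otimes R[x_i]^{S_m}$, a central subring.

First, $E$ is projective over $C$. It is a sum of rings of invariants of Young subgroups, so it suffices to show that $R[t_i,x_i]^{S_m}$ is free over $R[t_i]^{S_m}\otimes R[x_i]^{S_m}$. Following \cite{GS}, filter it lexicographically by the pair of partitions $(\lambda,\mu)$ formed by the exponents. The graded piece consists of the functions on $S_m$ invariant on the left under the stabilizer of $\lambda$ and on the right under that of $\mu$. The elementary symmetric polynomials act by inclusions of these spaces. Each space has a basis of characteristic functions of Bruhat intervals $[1,w]$, with $w$ maximal in its double coset. So the associated graded module is free, with one generator for each $w$.

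The group $S_m$ acts freely on $(\operatorname{Spec}B)^m$ outside codimension $2$, and preserves the volume form $\prod dx_i\wedge dt_i/t_i$. On the quotient of the free locus, $E$ is the endomorphism algebra of a vector bundle. So $\Hom_C(E,C)\simeq E$ as bimodules outside codimension $2$, and then everywhere by projectivity. As for symmetric orders in \cite{IR}, we conclude that
$$\RHom_{E^e}(E,E^e)=\RHom_{C^e}(E,C^e)=\Hom_C(E,C)[-2m]=E[-2m].\qedhere$$
\end{proof}

\subsection{Hochschild homology}
By the K\"unneth formula and cyclic invariance, $\HH_*(E,E_g)$ is computed by a tensor product of complexes. There is one factor for $X_0$ and one for each cycle of $g$ on the blocks of $U$. The first has torsion-free homology, because $g$ has order prime to $\ell$ on $X_0$. The others compute $\HH_*(\D(B),\D(B)_\sigma)$. Here either $\sigma=1$, or $\ell$ is odd and $\sigma(t,x)=(t^{-1},-x)$. So the next proposition completes the proof of Theorem~\ref{torsionfree}.

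\begin{prop}
The module $\HH_*(\D_m(B),\D_m(B)_\sigma)$ is torsion-free.
\end{prop}

\begin{proof}
\emph{Step 1.} For $V$ free on a set $Z$, we compute $\mathcal R(V)=\bigoplus_m\HH_*(\D_m(R),\D_m(V))$. The answer is dual to Donkin's ring of matrix invariants \cite{Do}.

Let $\mathcal X_j$ be the groupoid $(Z^j)^m/S_m$ of multisets of $m$ words of length $j$. Deleting the first or last letter gives a span $\mathcal X_j\leftarrow\mathcal X_{j+1}\to\mathcal X_j$. For $j=0$, pull-push on Young permutation modules is the functor of $\D_m(V)$. By cyclic invariance of Hochschild homology and Mackey's formula, we may replace $j$ by $j+1$.

Only multisets whose two images agree contribute. For $j\ge m!$, these consist of periodic words and are stable under the shift. They are thus indexed by multisets of primitive cyclic words $w$. A word $w$ of length $d$ and multiplicity $i$ contributes the Hochschild homology of $\D_i(R)^{\otimes d}$ twisted by the cyclic permutation. This is $\HH_*(\D_i(R))$. By quasi-heredity it lies in degree zero and is free on the classes of the Young permutation modules.

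So $\mathcal R(V)$ is a lattice, in degree zero, in the ring $\mathcal R(V)_\QQ=\Sym\bigl(\bigoplus_{d\ge1}(V_\QQ^{\otimes d})_{C_d}\bigr)$, where $C_d$ is cyclic of order $d$. By the Frobenius characteristic formula, it is the polynomial ring on the elements $h_i(w)$ defined by
$$\sum_{i\ge0}h_i(w)z^i=\exp\sum_{i\ge1}\frac{w^{\otimes i}}{i}z^i .$$
Its indecomposables have the basis $w^{\otimes i}/i$. The norm map identifies them with $\bigoplus_d(V^{\otimes d})^{C_d}$.

\emph{Step 2.} The bar resolution relative to $S$ shows that $\bigoplus_m\HH_*(\D_m(B),\D_m(B)_\sigma)$ is the homotopy of the simplicial ring $q\mapsto\mathcal R(B^{\otimes(q+1)})$. Its indecomposables are
$$K=\bigoplus_d(Z^{(d)})^{C_d},\qquad Z^{(d)}_q=(B^{\otimes(q+1)})^{\otimes d}.$$
Here $Z^{(d)}$ is the $d$-fold edgewise subdivision of the cyclic bar construction, with $\sigma$ inserted at each junction.

Filter the ring by powers of its augmentation ideal. The filtration is finite for each $m$, has associated graded $\Sym K$, and splits simplicially over $\QQ$. If $\pi_*\Sym K$ is torsion-free, the spectral sequence therefore degenerates and the proposition follows. The simplicial symmetric algebras on $R$, $R[1]$ and $R[2]$ have polynomial, exterior and divided power homotopy. So it suffices to show that $\pi_*K$ is free and lies in degrees at most $2$.

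\emph{Step 3.} The cyclic bar constructions of the monoids $\ZZ$ and $\mathbb N$ are equivalent, equivariantly for finite cyclic groups, to disjoint unions of points and circles with rotation actions \cite[\S2]{BHM}, \cite[\S2.2]{Hes}. So for $\sigma=1$, $Z^{(d)}$ is the module of chains on a space equivariantly equivalent to a disjoint union of tori of dimension at most $2$, on which $C_d$ acts by translations. Invariant chains compute a Bredon homology theory. On such a torus they give the homology of the quotient torus, as required.

Let $\sigma\ne1$. Since $2$ is invertible, it suffices to take invariants under the odd part of $C_d$. For $d$ even, applying $\sigma$ to alternate blocks reduces us to the previous case. Let $d$ be odd. The factor for $t$ is equivariantly equivalent to two points, since the fixed sets of all subgroups have the same two contractible components. The factor for $x$ is a summand of the chains on an equivariant double cover of the untwisted space. This cover is again equivalent to a union of points and circles with rotation actions.
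\end{proof}

\end{document}
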